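# Decomposition of the diagonal and odd-degree unirationality of cubic hypersurfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a smooth complex cubic hypersurface of dimension at least two has a unirational parametrization of odd degree if and only if it has an integral decomposition of the diagonal. A cohomological decomposition modulo 2 already suffices. In particular, every special cubic fourfold whose discriminant is not divisible by 4 has a unirational parametrization of odd degree, and a cubic threefold has one exactly when the minimal class of its intermediate Jacobian is algebraic. We also show that, for any unirational variety, the greatest common divisor of the degrees of its unirational parametrizations is a stable birational invariant.

## 1. Introduction

We work over $\mathbb C$, and varieties are irreducible. A *unirational parametrization* of an $n$-dimensional variety $Y$ is a dominant rational map $\mathbb P^n\dashrightarrow Y$. If $Y$ is unirational, we write $\operatorname{ud}(Y)$ for the greatest common divisor of the degrees of these maps.

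Throughout, $X\subset\mathbb P^{n+1}$ is a smooth cubic hypersurface of dimension $n\ge2$, with hyperplane class $h$ and diagonal $\Delta$. A *decomposition of the diagonal* is an equality
$$\Delta=X\times x+\gamma\quad\text{in }\mathrm{CH}_n(X\times X),\tag{1}$$
where $x\in X$ and $\gamma$ is supported on $D\times X$ for a closed subset $D\subsetneq X$. Its existence is equivalent to the universal triviality of $\mathrm{CH}_0(X)$.

A parametrization of degree $N$ gives such a decomposition of $N\Delta$ [V17, §1]. Every smooth cubic has a parametrization of degree 2. Hence a parametrization of odd degree implies (1). We prove the converse.

### Previous results

Let $\mathcal C_d$ be Hassett's divisor of special cubic fourfolds of discriminant $d$ [H00]. Voisin proved that (1) holds for $X\in\mathcal C_d$ when $4\nmid d$ [V17, Theorem 5.6]. She pointed out that her argument does not give a parametrization of odd degree, because the available rational surfaces need not be smooth or in general position. The existence of such parametrizations is the question studied in [H16] and [L].

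Hassett and Tschinkel [HT, H16] obtain them from rational surfaces in $X$ with isolated singularities. Suitable surfaces were found in a general member of $\mathcal C_d$ for $d=14,18,26,30,38$ by Nuer [N], and for $d=42$ by Lai [L]. The cubics with $d=14,26,38,42$ are now known to be rational (see [RS19, RS23]). To our knowledge, the question was open for every other $d$ not divisible by 4.

For cubic threefolds, Voisin showed that (1) is equivalent to the algebraicity of the minimal class $\theta^4/4!$ on the intermediate Jacobian. This holds on a nonempty countable union of subvarieties of codimension at most 3 in the 10-dimensional moduli space [V17, Theorem 1.7]. It fails for a very general cubic threefold, by Engel, de Gaay Fortman and Schreieder [EGS]. The first cubic threefolds with a parametrization of odd degree, a 2-dimensional family, were found by Yang, Yu and Zhu [YYZ]. They also gave almost diagonal examples in higher odd dimensions.

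### New results

Let $h_1,h_2$ be the two hyperplane classes on $X\times X$, and put
$$\eta=\sum_{i=0}^n h_1^ih_2^{n-i},\qquad \Omega=[\Delta]-\tfrac13\eta\in H^{2n}(X\times X,\mathbb Z[\tfrac13]).$$
Thus $\Omega$ is the projector onto primitive cohomology. For a smooth projective $n$-fold $Z$ and classes $\gamma,\gamma'\in H^{2n}(Z\times X,\mathbb Z)$, define
$$\tau(\gamma,\gamma')=\int_{Z\times X\times X}\mathrm{pr}_{12}^*\gamma\cdot \mathrm{pr}_{13}^*\gamma'\cdot \mathrm{pr}_{23}^*\Omega,\qquad \tau(\gamma)=\tau(\gamma,\gamma).$$
This is a symmetric bilinear form. All congruences below are taken over $\mathbb Z[\frac13]$.

**Theorem A.** *For a smooth complex cubic hypersurface $X$ of dimension $n\geq 2$, the following are equivalent.*

(i) *$X$ has a unirational parametrization of odd degree.*

(ii) *$X$ has a decomposition of the diagonal.*

(iii) *Equality (1) holds in $H^{2n}(X\times X,\mathbb Z/2)$ for some algebraic cycle $\gamma$ supported on $D\times X$, with $D\subsetneq X$ closed.*

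(iv) *There are a smooth projective $n$-fold $Z$ and an $n$-cycle $\gamma$ on $Z\times X$, with no component dominating $Z$, such that $\tau(\gamma)\not\equiv0\pmod 4$.*

**Corollary B.** *Every cubic fourfold in $\mathcal C_d$ with $4\nmid d$ has a unirational parametrization of odd degree. More generally, so does every smooth cubic of dimension $2k\geq 2$ that carries a $k$-cycle $\sigma$ with*
$$3\sigma^2-(\sigma\cdot h^k)^2\not\equiv0\pmod4.$$

Infinitely many of these divisors have an irrational very general member. For example, Fay's criterion [Fa] applies to $\mathcal C_{6p}$ for every prime $p\equiv5\pmod 6$.

**Corollary C.** *A smooth cubic threefold has a unirational parametrization of odd degree if and only if $\theta^4/4!$ is algebraic on its intermediate Jacobian. In particular, this happens on subvarieties of dimension at least 7 of the moduli space.*

**Corollary D.** *In a family of smooth cubics over a variety, if the very general member has a unirational parametrization of odd degree, then every member has one.*

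Corollary C answers Question 1.3 of [YYZ], and Corollary D answers their Question 1.5 for cubics. The implication (iii) $\Rightarrow$ (ii) strengthens [V17, Theorem 1.1]. That theorem assumes an integral cohomological decomposition, and also that $H^*(X,\mathbb Z)/H^*(X,\mathbb Z)_{\rm alg}$ has no 2-torsion.

One step of the proof applies to all unirational varieties.

**Theorem E.** *Let $Y$ be a projective variety, $U$ an open subset of an affine space of any dimension, and $U\to Y$ a dominant morphism. If the generic fibre has a point over a finite extension $L$ of $\mathbb C(Y)$, then $\operatorname{ud}(Y)$ divides $[L:\mathbb C(Y)]$.*

*Consequently, $\operatorname{ud}$ is a stable birational invariant, and $\operatorname{ud}(Y)=1$ whenever $Y$ is retract rational.*

We do not bound the odd degree in Theorem A. Nor do we decide whether its conditions hold for a very general cubic fourfold, or for a very general member of $\mathcal C_d$ with $4\mid d$.

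### Method

Theorem E lets us replace rational $n$-folds by arbitrary $n$-folds whose map to $X$ factors rationally through an affine space. We call such maps *liftable*. We show that, modulo 2 and trivial classes, every cycle $\gamma$ as in (iv) is a sum of liftable cycles. We then move it to a finite correspondence over $Z$ and join the points of each fibre in pairs. A congruence for the resulting family of secant lines shows that $\tau(\gamma)\equiv0\pmod4$ unless some liftable map has odd degree.

The use of secant lines and of $X^{[2]}$ comes from [HT, GS, V17]. Proposition 4.1 is modelled on results of Shen [S] and Mboro [M] on generating cycles by families of lines.

### Results used

An *iterated blow-up* is a variety obtained from some $\mathbb P^N$ by finitely many blow-ups along smooth irreducible centres of codimension at least 2. Besides standard intersection theory [Fu], the proofs of Theorems A and E use the following facts.

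* **(F1)** (Hironaka.) A rational map from $\mathbb P^N$ to a projective variety becomes a morphism on an iterated blow-up that is an isomorphism over the domain of definition.
* **(F2)** Every point of an iterated blow-up has a neighbourhood isomorphic to an open subset of $\mathbb A^N$ [Gr, 3.5.E], [BB, Proposition 2.6].
* **(F3)** If $Z$ and $P$ are smooth projective varieties and $\dim Z=n$, every class in $\mathrm{CH}_n(Z\times P)$ is represented by a cycle whose components are finite over $Z$. This is the Friedlander–Lawson moving lemma [FL, Theorem 3.1], applied to the bounded family of subvarieties $\{z\}\times P$.
* **(F4)** The cubic $X$ has a parametrization of degree 2, its lines form a family of dimension $2n-4$, and its Gauss map is finite (see [CG, Appendix B] and [Hu]).

## 2. Rational divisors on rational varieties

**Proposition 2.1.** *The Picard group of an iterated blow-up is generated by prime divisors that are rational varieties.*

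*Proof.* This is clear for $\mathbb P^N$. Assume it for $P$, and let $P'$ be the blow-up of $P$ along $W$, with exceptional divisor $E$. Then $\operatorname{Pic}P'$ is generated by $E$ and the strict transforms of rational prime divisors of $P$. It suffices to show that $E$ is linearly equivalent to an integral combination of rational prime divisors.

Choose $w\in W$. By (F2), we may identify a neighbourhood $U\subset P$ of $w$ with an open subset of $\mathbb P^N$. We use this chart to identify $\mathbb C(P')$ with $\mathbb C(\mathbb P^N)$. Let $\overline W\subset \mathbb P^N$ be the closure of $W\cap U$.

Consider the prime divisors of $P$ whose valuations have centres of codimension at least 2 on $\mathbb P^N$. They lie in $P\setminus U$, so there are finitely many. Call their valuations $v_i$ and their centres $C_i\subset\mathbb P^N$. Each $C_i$ is disjoint from $U$, since a valuation has only one centre on $P$. Every other prime divisor of $P$ defines the same valuation as a hypersurface of $\mathbb P^N$, and is birational to that hypersurface.

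Project from a general point $o\in\mathbb P^N$. Since $\overline W$ has codimension at least 2, it maps birationally onto its image. The cones over the $C_i$ with vertex $w$ have dimension at most $N-1$, so they do not contain $o$. Hence the image of $w$ is not in the image of any $C_i$.

Choose a hyperplane at infinity through $o$ that contains neither $w$ nor any $C_i$. In suitable affine coordinates $(y,t)=(y_1,\dots,y_{N-1},t)$, the projection is $(y,t)\mapsto y$. There is then a polynomial $g(y)$ that vanishes on every $C_i\cap\mathbb A^N$ but not at $w$. Thus
$$v_i(g)>0,\qquad \operatorname{ord}_E(g)=0.$$

On $\overline W$, the coordinate $t$ is a rational function of $y$. So there is a polynomial
$$f=a(y)t+b(y)$$
vanishing on $\overline W$, with $a,b$ coprime and $a|_{\overline W}\ne0$. Since $\partial f/\partial t=a$, we have $\operatorname{ord}_E(f)=1$.

Choose $m\geq 1$ with $m\,v_i(g)>v_i(f)$ for all $i$, and put $f'=f+cg^m$ for a general $c\in\mathbb C^*$. Each irreducible factor of $a$ divides $b+cg^m$ for at most one value of $c$. Hence $a$ and $b+cg^m$ are coprime. Both $f$ and $f'$ are therefore irreducible and linear in $t$, so they define rational hypersurfaces. By construction,
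$$\operatorname{ord}_E(f/f')=1,\qquad v_i(f/f')=0\quad\text{for all }i.$$
Apart from $E$, any component of the divisor of $f/f'$ on $P'$ is thus birational to $\{f=0\}$, to $\{f'=0\}$, or to the hyperplane at infinity. All three are rational. ∎

*Proof of Theorem E.* Let $n=\dim Y$, which we may assume positive. Choose a hypersurface $Y'\subset\mathbb P^{n+1}$ with function field $L$. The given $L$-point of $U\subset\mathbb A^N$ has $N$ coordinates in $L$. Lift them to the local ring $\mathcal O_{\mathbb P^{n+1},Y'}$. This gives a rational map
$$\mathbb P^{n+1}\dashrightarrow U\to Y,$$
defined at the generic point of $Y'$, whose restriction to $Y'$ has degree $[L:\mathbb C(Y)]$.

Resolve it by (F1) to a morphism $P\to Y$. The push-forward
$$\operatorname{Pic}P=\mathrm{CH}_n(P)\longrightarrow \mathrm{CH}_n(Y)=\mathbb Z$$
sends the strict transform of $Y'$ to $[L:\mathbb C(Y)]$. It sends a rational prime divisor either to 0 or to the degree of a unirational parametrization of $Y$. The first assertion now follows from Proposition 2.1.

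If $Y$ is retract rational, we can take $L=\mathbb C(Y)$, so $\operatorname{ud}(Y)=1$.

Clearly $\operatorname{ud}(Y\times\mathbb P^r)$ divides $\operatorname{ud}(Y)$. Conversely, take a parametrization of $Y\times\mathbb P^r$ of degree $m$, with domain $U\subset\mathbb A^{n+r}$. For general $p\in\mathbb P^r$, the preimage of $Y\times\{p\}$ gives a zero-cycle of degree $m$ on the generic fibre of $U\to Y$. Hence $\operatorname{ud}(Y)$ divides $m$. ∎

## 3. Liftable points of a cubic

**Definition.** Let $L\supset\mathbb C$ be a field. A point $x\in X(L)$ is *liftable* if it lies in the image of $U(L)$ for some $\mathbb C$-morphism $U\to X$, where $U$ is open in an affine space over $\mathbb C$. A morphism $Y\to X$ from a variety is *liftable* if the corresponding point of $X(\mathbb C(Y))$ is liftable.

Liftability persists under field extension. Complex points are liftable, and so are morphisms from rational varieties. We give a non-dominant map degree 0. Theorem E then implies:
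$$\text{if }\dim Y=n\text{ and }Y\to X\text{ is liftable, then }\operatorname{ud}(X)\mid\deg(Y\to X).\tag{2}$$

**Lemma 3.1.** *Let $V$ be a smooth variety and $g:V\to X$ a liftable morphism. Then $g(v)$ is liftable for every field $L\supset \mathbb C$ and every $v\in V(L)$.*

*Proof.* This is the Lang–Nishimura argument. By (F1), $g$ factors as $V\dashrightarrow P\to X$, where $P$ is an iterated blow-up. Let $A$ be the local ring of $V$ at the image of $v$, with residue field $\kappa\subset L$. Since $A$ is regular, it is dominated by a valuation ring of $\mathbb C(V)$ with residue field $\kappa$. The valuative criterion for the projective variety $P$ gives a $\kappa$-point of $P$ lying over $g(v)$. Now apply (F2). ∎

We fix the following notation.

* $\beta:B\to X\times X$ is the blow-up of $\Delta$, with exceptional divisor $E$ and projections $p_1,p_2:B\to X$.
* $H=X^{[2]}$, and $\pi:B\to H$ is the natural flat double cover.
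* For $\xi\in H$, the line spanned by $\xi$ is $\ell_\xi$. The open set where $\ell_\xi\not\subset X$ is $H^\circ$.
* $\nu:H^\circ\to X$ is the morphism sending $\xi$ to the residual point of $\ell_\xi\cap X$.
* $\mathbb T_x\subset\mathbb P^{n+1}$ is the tangent hyperplane to $X$ at $x$.

We will use that $\operatorname{Sym}^2\mathbb A^N\cong\mathbb A^N\times(\mathbb A^N/\pm1)$ is rational.

**Lemma 3.2.** *If $x,y\in X(L)$ satisfy $x\in\mathbb T_y$ and $\mathbb T_x\ne\mathbb T_y$, then $x$ is liftable.*

*Proof.* By (F4), there is a finite étale double cover $U\to X^\circ$, with $U\subset\mathbb A^n$ and $X^\circ\subset X$ dense open subsets. Let $\Gamma\subset U\times U$ be the graph of its covering involution. Set
$$V=\operatorname{Bl}_\Gamma\big((U\times U)\setminus\Delta_U\big)/\mathfrak S_2,$$
where $\mathfrak S_2$ exchanges the factors. The action is free, so $V$ is a smooth rational variety.

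Since $U\to X$ is étale, this blow-up is a base change of $\beta$. We obtain a morphism $V\to H$. The exceptional divisor of the blow-up is $\Gamma\times_XE$, and $\mathfrak S_2$ acts by the covering involution on $\Gamma$ and trivially on $E$. So its image in $V$ maps isomorphically onto the locus of non-reduced subschemes supported in $X^\circ$.

Apply Lemma 3.1 to the preimage of $H^\circ$ in $V$. It shows that $\nu(\xi)$ is liftable whenever $\xi$ is a point of $H^\circ$, over any field, that represents a non-reduced subscheme supported in $X^\circ$.

Now consider
$$I=\{(y,x)\in X\times X: x\in\mathbb T_y,\ \mathbb T_x\ne\mathbb T_y\}.$$
The fibre of $I$ over $y$ is the smooth locus of $X\cap\mathbb T_y$. So the first projection is smooth of relative dimension $n-1$. Hence $I$ is smooth, and each of its components has dimension $2n-1$ and dominates the first factor.

By (F4), the pairs lying on a line of $X$ form a set of dimension at most $2n-2$. Therefore, at the generic point $(y,x)$ of a component of $I$, we have $y\in X^\circ$, and the line through $y$ and $x$ meets $X$ in $2y+x$. This $x$ is liftable by the first part of the proof. Apply Lemma 3.1 to the second projection on each component of $I$. ∎

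**Lemma 3.3.**

(a) *If $x\in X(L)$ lies on a line of $X_L$ defined over $L$, then $x$ is liftable.*

(b) *If $y\in X(\mathbb C)$, every point of $X\cap\mathbb T_y$, over any field, is liftable.*

(c) *Let $\xi\in H(L)$ be a reduced subscheme whose closed points are liftable over their residue fields. Then every point of $\ell_\xi\cap X_L$, over any extension of $L$, is liftable.*

*Proof.* (a) The Gauss map is finite and $L$ is infinite. So the line has an $L$-point $y$ with $\mathbb T_y\ne\mathbb T_x$. The line lies in $\mathbb T_y$, and Lemma 3.2 applies.

(b) Lemma 3.2 applies unless $\mathbb T_x=\mathbb T_y$. In that case $x$ is one of finitely many complex points.

(c) By (a), we may assume $\xi\in H^\circ(L)$. It remains to show that $\nu(\xi)$ is liftable.

Suppose $\xi$ consists of two $L$-points, lifted through $\rho_1:U_1\to X$ and $\rho_2:U_2\to X$. Then $\nu(\xi)$ lifts through the map $(u_1,u_2)\mapsto\nu(\{\rho_1u_1,\rho_2u_2\})$, which is defined on an open subset of $U_1\times U_2$.

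Otherwise $\xi$ is a point over a quadratic extension $L'/L$, lifted to some $u\in U(L')$. Its conjugate $\bar u$ differs from $u$. So $\{u,\bar u\}$ is an $L$-point of the smooth rational variety $((U\times U)\setminus\Delta_U)/\mathfrak S_2$. The residual-point map is regular near this point and takes it to $\nu(\xi)$. Apply Lemma 3.1. ∎

## 4. Cycles with positive-dimensional fibres

Let $q:\Lambda\to H$ be the family of lines $\ell_\xi$. It is the bundle of one-dimensional subspaces of a rank 2 subbundle $\mathcal S\subset\mathcal O_H^{n+2}$. Let $\varphi:\Lambda\to\mathbb P^{n+1}$ be the natural map, and $\zeta$ the pull-back of the hyperplane class. We suppress $q^*$ on divisor classes.

The universal length two subscheme embeds $B$ as a divisor in $\Lambda$, with $q|_B=\pi$ and $\varphi|_B=p_1$. Write
$$\varphi^*X=B+B'.$$
Then $B'$ is an effective Cartier divisor. Its part $B'^\circ$ over $H^\circ$ is the graph of $\nu$.

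There is a class $\mu\in\operatorname{Pic}H$ with $[B]=2\zeta+\mu$, and hence $[B']=\zeta-\mu$. Put $\delta=c_1(\mathcal S^\vee)+\mu$. We have $K_{\Lambda/H}=-2\zeta+c_1(\mathcal S^\vee)$. Apply adjunction to the double cover $B\to H$, which is ramified along $E$, and to the isomorphism $B'^\circ\to H^\circ$. This gives
$$\pi^*\delta=E,\qquad (\delta-2\mu-\zeta)|_{B'^\circ}=0.\tag{3}$$

Let $Z$ be a smooth projective variety. Let $\mathcal L\subset\mathrm{CH}_*(Z\times X)$ be the subgroup generated by the classes $f_*[Y]$, where $Y$ is a projective variety and $f:Y\to Z\times X$ is a morphism whose second component is liftable. Define the graded subgroup
$$\mathcal N=\mathcal L+2\,\mathrm{CH}_*(Z\times X)+\mathrm{pr}_Z^*\mathrm{CH}_*(Z).$$

**Proposition 4.1.** *If $\Sigma\subset Z\times X$ is a subvariety with $\dim\mathrm{pr}_Z(\Sigma)<\dim\Sigma$, then $[\Sigma]\in\mathcal N$.*

*Proof.* We use the same letters for maps and divisors after taking the product with $Z$.

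*Step 1: ambient classes.* Fix $y\in X(\mathbb C)$. Every multiple of $h$ is represented by a cycle on $Z\times(X\cap\mathbb T_y)$. So Lemma 3.3(b) gives $h\cdot\mathrm{CH}_*(Z\times X)\subset\mathcal L$. By the projective bundle formula, $\mathcal N$ therefore contains all classes restricted from $Z\times\mathbb P^{n+1}$.

*Step 2: residual points.* For $w\in\mathrm{CH}_*(Z\times H)$, define classes on $Z\times X$ by
$$s(w)=\varphi_*(B\cdot q^*w)=p_{1*}\pi^*w,\qquad r(w)=\varphi_*(B'\cdot q^*w).$$
Here the intersections are taken in the Chow groups of $Z\times B$ and $Z\times B'$. By the projection formula, $s(w)+r(w)$ is the restriction of $\varphi_*q^*w$ to $Z\times X$. Step 1 gives
$$s(w)+r(w)\in\mathcal N.$$

By (3) and the localization sequence, the class
$$r(\delta w)-2r(\mu w)-h\cdot r(w)$$
is the push-forward of a cycle on $Z\times(B'\setminus B'^\circ)$. A point of $B'\setminus B'^\circ$ is a pair $(\xi,x)$ with $x\in\ell_\xi\subset X$. So this class lies in $\mathcal L$ by Lemma 3.3(a). It follows that $r(\delta w)\in\mathcal N$, and hence
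$$s(\delta w)\in\mathcal N\quad\text{for all }w.\tag{4}$$

*Step 3: the class of $\Sigma$.* Put $Z_0=\mathrm{pr}_Z(\Sigma)$ and $k=\dim\Sigma-\dim Z_0\ge1$. Choose a smooth dense open subset $\Sigma^\circ\subset\Sigma$ that is smooth over $Z_0$. Let $R\subset Z\times B$ be the closure of the complement of the diagonal in $\Sigma^\circ\times_{Z_0}\Sigma^\circ$.

Then $R$ is reduced of pure dimension $\dim\Sigma+k$. It is invariant under the involution of $B$ and has no component in $Z\times E$. Hence $[R]=\pi^*w$ for a cycle $w$ on $Z\times H$. By (3),
$$s(\delta^kw)=p_{1*}(E^k\cdot[R]).$$

This class is supported on $\Sigma$ and has dimension $\dim\Sigma$. So it is a multiple of $[\Sigma]$, and the multiplicity can be computed over $\Sigma^\circ$. There, $R\cap(Z\times E)$ is the exceptional divisor of the blow-up of the diagonal of $\Sigma^\circ\times_{Z_0}\Sigma^\circ$. It is a $\mathbb P^{k-1}$-bundle over $\Sigma^\circ$, on whose fibres $E$ restricts to $\mathcal O(-1)$. Therefore
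$$s(\delta^kw)=(-1)^{k-1}[\Sigma].$$
Since $k\ge1$, the proposition follows from (4). ∎

## 5. A congruence for secant lines

For $w\in\mathrm{CH}_n(H)$, put
$$e(w)=\int_{q^*w}\zeta^{n+1}.$$
This is the number of lines of the family $w$ through a general point of $\mathbb P^{n+1}$.

**Proposition 5.1.** *For every $w\in\mathrm{CH}_n(H)$,*
$$\int_{\pi^*w}\beta^*\Omega\equiv2e(w)\pmod4.$$

*Proof.* We also write $h_1,h_2,\eta$ for the pull-backs of these classes to $B$. The bundle $\pi^*\mathcal S$ has the subbundle $\mathcal O(-h_1)$, and the natural map $\mathcal O(-h_2)\to\pi^*\mathcal S/\mathcal O(-h_1)$ has zero divisor $E$. So $\pi^*\mathcal S^\vee$ has Chern roots
$$\alpha=h_1,\qquad\alpha'=h_2-E.$$
Every integral symmetric polynomial in $\alpha,\alpha'$ is pulled back from $H$. In particular,
$$\lambda:=\sum_{i=0}^n\alpha^i\alpha'^{\,n-i}=\pi^*q_*\zeta^{n+1},\qquad\text{so}\qquad\int_{\pi^*w}\lambda=2e(w).$$

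For a power series $c(z)=\sum c_jz^j\in\mathbb Z[[z]]$, write
$$\langle c\rangle=\sum_{j=0}^{n-1}c_j\,h_2^j\,(-E)^{n-j}.$$
The difference $\lambda-\eta$ is a multiple of $E$, and $h_1E=h_2E$. We may therefore replace $h_1$ by $h_2$ in this difference. The binomial theorem then gives
$$\lambda=\eta+\langle(1+z)^{n+1}\rangle.$$
The normal bundle of $\Delta$ is $T_X$, with total Chern class $(1+h)^{n+2}/(1+3h)$. The key formula for a blow-up [Fu, Proposition 6.7(a)] gives
$$\beta^*[\Delta]=-\left\langle\frac{(1+z)^{n+2}}{1+3z}\right\rangle.$$
Combining these formulas, we obtain
$$\beta^*\Omega-\lambda=-\frac43\eta-2\left\langle\frac{(1+z)^{n+1}(1+2z)}{1+3z}\right\rangle\equiv2\langle(1+z)^n\rangle\pmod4.$$

It remains to show that $\langle(1+z)^n\rangle=\alpha'^{\,n}-h_2^n$ has even degree on $\pi^*w$. This cycle is invariant under the involution of $B$. So $h_2^n$ and $h_1^n=\alpha^n$ have the same degree on it, and
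$$\int_{\pi^*w}(\alpha'^{\,n}-h_2^n)\equiv\int_{\pi^*w}(\alpha'^{\,n}+\alpha^n)\pmod2.$$
The last integrand is pulled back from $H$, and $\pi$ has degree 2. So the last integral is even. ∎

**Lemma 5.2.** *Let $W$ be a projective $n$-fold and $f:W\to H$ a morphism. Suppose that the corresponding $\xi\in H(\mathbb C(W))$ satisfies the hypothesis of Lemma 3.3(c). Then $\operatorname{ud}(X)$ divides $e(f_*[W])$.*

*Proof.* The number $e=e(f_*[W])$ is the degree of the map $\Lambda_W=W\times_H\Lambda\to\mathbb P^{n+1}$. We may assume $e\ne0$. Then the map is surjective, and $X$ pulls back to a Cartier divisor on $\Lambda_W$. Let $\sum m_iY_i$ be its associated cycle. The projection formula gives
$$e=\sum m_i\deg(Y_i\to X).$$

If $Y_i$ dominates $W$, then $Y_i\to X$ is liftable by Lemma 3.3(c). Otherwise, since $\dim Y_i=n$, it is the whole $\mathbb P^1$-bundle over a divisor of $W$. The lines of this bundle lie in $X$, so $Y_i\to X$ is liftable by Lemma 3.3(a). Now apply (2). ∎

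## 6. Proofs of the main results

We first record three properties of $\Omega$ and $\tau$. The formula $\chi(X)=\frac13((-2)^{n+2}-1)+n+2$ for the Euler characteristic gives
$$\int_\Delta\Omega=\chi(X)-(n+1)=\frac{(-2)^{n+2}+2}{3}\equiv2\pmod4.\tag{5}$$
Since $\int_Xh^n=3$, the push-forward of $\Omega$ to either factor vanishes, and so does its restriction to $x\times X$. Hence
$$\tau(z\times X,\,\cdot\,)=0,\qquad\tau(Z\times x,\,\cdot\,)=0\tag{6}$$
for all points $z\in Z$ and $x\in X$. Finally, bilinearity and symmetry give
$$\tau(\gamma+2\gamma')\equiv\tau(\gamma)\pmod4\tag{7}$$
for all integral classes $\gamma,\gamma'$.

**Proposition 6.1.** *Suppose that $\operatorname{ud}(X)$ is even. Let $Z$ be a smooth projective $n$-fold, and $\gamma$ an $n$-cycle on $Z\times X$ with no component dominating $Z$. Then $\tau(\gamma)\equiv0\pmod4$.*

*Proof.* *Step 1: reduction to a finite correspondence.* Every component of $\gamma$ satisfies the hypothesis of Proposition 4.1, so $\gamma\in\mathcal N$. By (6) and (7), it suffices to prove the congruence for an arbitrary $n$-dimensional class $\gamma\in\mathcal L$.

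Let $f_*[Y]$ be a generator of $\mathcal L$ of dimension $n$. By (F1), the map $Y\to X$ factors as $Y\dashrightarrow P\to X$ with $P$ an iterated blow-up. So $f_*[Y]$ is the push-forward of a class in $\mathrm{CH}_n(Z\times P)$. Apply (F3) to these classes, and use (7) to reduce all coefficients modulo 2. We may then assume
$$\gamma=(\mathrm{id}\times\rho)_*[D].$$
Here $P$ is now a finite disjoint union of iterated blow-ups, $\rho:P\to X$ is a morphism, and $D\subset Z\times P$ is reduced of pure dimension $n$ and finite over $Z$.

Consider $D\times_ZD=\mathrm{pr}_{12}^{-1}D\cap\mathrm{pr}_{13}^{-1}D$ inside the smooth scheme $Z\times P\times P$. Its components have dimension at least $n$ and are finite over $Z$. So the intersection is proper, and every component dominates $Z$. Each intersection multiplicity is 1, because $D\to Z$ is generically étale. Therefore
$$\tau(\gamma)=\sum_C\int_C(\rho\times\rho)^*\Omega,\tag{8}$$
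where $C$ runs over the components of $D\times_ZD$. Each $C$ has two maps to $X$. Both factor through $P$, so both are liftable by (F2).

*Step 2: components that map into $\Delta$.* Such a component contributes
$$\deg(C\to X)\int_\Delta\Omega$$
to (8). The first factor is even by (2), and the second is even by (5). So the contribution is divisible by 4.

*Step 3: the other components.* Let $R$ be their union. Choose a dense open subset $Z^\circ\subset Z$ over which $D$ is étale and over which no point of $R$ maps to $\Delta$. Let $R^\circ$ be the part of $R$ over $Z^\circ$.

Exchanging the two copies of $P$ acts freely on $R^\circ$. The quotient $W^\circ$ has a morphism to $H$, and $R^\circ=W^\circ\times_HB$. Choose projective models $W_j$ of the components of $W^\circ$ on which this morphism extends to $f_j:W_j\to H$. Put $w=\sum_jf_{j*}[W_j]$.

Since $\pi$ is finite and flat, every component of $W_j\times_HB$ dominates $W_j$. Hence $\beta_*\pi^*w$ is the push-forward of $[R]$ to $X\times X$. By Proposition 5.1, the contribution of $R$ to (8) is
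$$\int_{\pi^*w}\beta^*\Omega\equiv2e(w)\pmod4.$$

The generic point of $W_j$ defines a reduced subscheme of length two. Its closed points are generic points of components of $R$, with their first map to $X$. They are liftable by Step 1. Lemma 5.2 now shows that $e(w)$ is even. So the contribution of $R$ is also divisible by 4. ∎

*Proof of Theorem A.* The implication (i) $\Rightarrow$ (ii) was recalled in the introduction, and (ii) $\Rightarrow$ (iii) is immediate.

Assume (iii) and take $Z=X$. The integral classes $[\gamma]$ and $[\Delta]-[X\times x]$ differ by twice an integral class. By (7), (6) and (5),
$$\tau(\gamma)\equiv\tau(\Delta-X\times x)=\tau(\Delta)=\int_\Delta\Omega\equiv2\pmod4.$$
This proves (iv).

Assume (iv). By Proposition 6.1, $\operatorname{ud}(X)$ is odd. So some unirational parametrization of $X$ has odd degree, which is (i). ∎

*Proof of Corollary B.* Let $n=2k$, $Z=\mathbb P^n$ and $\gamma=\mathbb P^k\times\sigma$. No component of $\gamma$ dominates $Z$, and
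$$\tau(\gamma)=\sigma^2-\tfrac13(\sigma\cdot h^k)^2.$$
So condition (iv) of Theorem A holds, which proves the general statement.

If $X\in\mathcal C_d$, there is an integral Hodge class $\sigma\in H^4(X,\mathbb Z)$ with $3\sigma^2-(\sigma\cdot h^2)^2=d$. It is algebraic, because the integral Hodge conjecture holds for cubic fourfolds [V13, Theorem 1.4]. The general statement therefore applies when $4\nmid d$. ∎

*Proof of Corollary C.* Combine Theorem A with [V17, Theorem 1.7], stated in the introduction. ∎

*Proof of Corollary D.* In a smooth projective family, if the very general fibre has a decomposition of the diagonal, then every fibre has one [V15, §2]. Apply the equivalence of (i) and (ii). ∎
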